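\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\van}{_{\mathit{van}}}
\newcommand{\prim}{_{\mathit{prim}}}
\newcommand{\Psm}{P^{\mathit{sm}}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\idb}{\mathfrak{b}}
\newcommand{\idq}{\mathfrak{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
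\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{The homology of the space of marked hyperplane sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of even dimension, and let $T$ be the space of its smooth hyperplane sections with a marking of the vanishing cohomology. We prove that $H_k(T,\ZZ)$ is finitely generated once the embedding is sufficiently ample, in terms of $k$ and $\dim X$ alone. The proof rests on a connectivity theorem for nodal degenerations.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a connected complex projective manifold of dimension $d=n+1\geq 2$, embedded by a very ample line bundle $L$. Its smooth hyperplane sections form an open subset $\Psm$ of $P=|L|$, and the group $G=\pi_1(\Psm)$ acts on the lattice
\[
V=H^n(S_0,\ZZ)\van/\text{torsion}
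\]
of one such section $S_0$. Write $\Gamma$ for the image of this action and $N$ for its kernel.

Two kinds of covering space of $\Psm$ go with the action. The pairs consisting of a smooth section and a class in its vanishing lattice form a space $T\van$, whose component $T\van(\alpha)$ belongs to the stabilizer of $\alpha\in V$. All these components are covered by the space $T$ of \emph{marked} hyperplane sections, which belongs to $N$.

Confirming a prediction of Clemens, Schnell \cite{Schnell} showed that these coverings detect the primitive cohomology of $X$. His tube mapping embeds $H^d(X,\QQ)\prim$ into $H^1(T\van,\QQ)$. For even $d$ and embeddings of high degree, it also embeds it into $\Hom_\Gamma(N^{\mathit{ab}},V_\QQ)$.

These are lower bounds. The coverings have infinitely many sheets, so it is not clear that any upper bound exists. We prove that one does when $d$ is even. It holds with integer coefficients, and in a range of degrees that grows with the ampleness of $L$.

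\subsection*{Review of earlier work}

For even $d$, the group $\Gamma$ is arithmetic \cite{Janssen,Beauville}. Much less is known about $N$. Carlson and Toledo \cite{CT} showed that it is large for hypersurfaces in projective space. Individual components of $T\van$ were studied by Fu \cite{Fu} and Zhang \cite{Zhang}.

The stable cohomology of $\Psm$ itself is known \cite{Tommasi,Aumonier1}. So is that of spaces of hypersurfaces with marked points \cite{AD}, or with a map to a $2n$-connected space \cite{Aumonier2}. The last result does not reach $T\van$, which corresponds to maps to $K(\ZZ,n)$.

The counterpart of $T$ for moduli of curves is Torelli space. Johnson \cite{Johnson} proved that the Torelli group is finitely generated in genus $g\geq3$. Gaifullin \cite{Gaifullin} recently proved that its $k$-th homology is finitely generated for $k\leq g-2$. For manifolds of high dimension there is a related theorem of Kupers \cite{Kupers}. None of these applies to $T$, even for plane curves.

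From Gaifullin we take the idea of controlling the action of one transvection and then invoking bounded generation. His control comes from the complex of homologous curves. That tool is missing here, because on a sufficiently ample hypersurface the vanishing cycles of a bounded number of nodes are linearly independent. Most of the paper is devoted to a substitute.

\subsection*{The finiteness theorem}

Recall that $L$ is \emph{$a$-jet ample} if $H^0(X,L)$ maps onto $\bigoplus_i L\otimes\mathcal O_X/\mathfrak m_{x_i}^{a_i}$ whenever the points $x_i$ are distinct and $\sum a_i\leq a+1$. The $a$-th power of a very ample line bundle has this property.

\begin{theorem}\label{thm:main}
For every even $d\geq2$ and every $k\geq0$, there is an integer $a=a(d,k)$ with the following property. If $X$ has dimension $d$ and $L$ is $a$-jet ample, then $H_q(T,\ZZ)$ is a finitely generated abelian group for all $q\leq k$.
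\end{theorem}

Nothing is assumed about the topology of $X$. The theorem covers plane curves of large degree, curves on arbitrary surfaces, and hypersurfaces of large degree and any odd dimension.

The substitute for the complex of curves is Theorem~\ref{thm:nodes} below. In its simplest case, it says that for $\alpha\neq0$, every cycle of small dimension in $T\van(\alpha)$ can be moved to the nodal degenerations whose vanishing cycles pair nontrivially with $\alpha$.

From now on $d$ is even. The words \emph{sufficiently ample} mean $a$-jet ample, where $a$ depends only on $d$ and on the integers fixed in the statement at hand. A \emph{bounded} quantity is one with a bound of the same kind. We do not make these bounds explicit.

\section{An application of the result to the kernel of monodromy}

\begin{corollary}\label{cor:main}
Let $k\geq2$, and let $L$ be sufficiently ample.
\begin{enumerate}
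\item The groups $N^{\mathit{ab}}$ and $H_2(N,\ZZ)$ are finitely generated.
\item $H_q(T\van(\alpha),\ZZ)$ is finitely generated for all $\alpha\in V$ and $q\leq k$.
\item For $q\leq k$, a subgroup of finite index in $\Gamma$ acts on $H^q(T,\QQ)$ through an algebraic representation of $\Sp(V_\QQ)$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $N=\pi_1(T)$, and $H_2(N,\ZZ)$ is a quotient of $H_2(T,\ZZ)$. This gives (1). The stabilizer $\Gamma_\alpha$ is arithmetic, hence of type $FP_\infty$ \cite{BS}. So (2) follows from the spectral sequence of the covering $T\to T\van(\alpha)$. Assertion (3) holds for every finite-dimensional representation of $\Gamma$ \cite[Section~16]{BMS}.
\end{proof}

In particular, $N^{\mathit{ab}}\otimes\QQ$ is a finite sum of irreducible $\Gamma$-modules, and the tube mapping accounts for one isotypic component. Indeed, suppose that $d\geq4$ and that the embedding has sufficiently high degree, now depending on $X$. Then $H^1(G,V_\QQ)\simeq H^d(X,\QQ)\prim$ by an observation of Clemens \cite[Section~5]{Schnell}, while $H^1(\Gamma,V_\QQ)$ and $H^2(\Gamma,V_\QQ)$ vanish \cite{Borel}. Thus $V_\QQ$ occurs in $N^{\mathit{ab}}\otimes\QQ$ exactly $\dim H^d(X,\QQ)\prim$ times.

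\section{Proof of the main theorem}\label{sec:proof}

The proof has three steps. We state them here and deduce Theorem~\ref{thm:main}; the steps themselves occupy the later sections.

\subsection*{Prescribed singularities}

For the sake of induction we must allow some fixed singular points. In local coordinates $(z,w)=(z,w_1,\dots,w_n)$, consider the monomial ideals
\[
\ida_1=(z,w)^2,\qquad \ida_{2m}=(z^{2m+1})+z^{m+1}(w)+(w)^2 .
\]
A general element of $\ida_\mu$ has a singularity of type $A_\mu$. Let $\Sigma\subseteq X$ be a finite set, with coordinates and one of these ideals at each point. The size of $\Sigma$ and the indices $\mu$ are always bounded.

The sections lying in the given ideals form a linear subspace $\Lambda=\Lambda_\Sigma$ of $P$. Let $\Lambda^\circ_\Sigma$ be the open subset where the singularities at $\Sigma$ have exactly the prescribed types. Let $Y_\Sigma\subseteq\Lambda_\Sigma^\circ$ be the subset where there are no other singularities; it is the complement of a hypersurface in $\Lambda$. We write $S_s$ for the divisor of $s$, and put $S_s^\circ=S_s\setminus\Sigma$.

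Now allow additional nodes away from $\Sigma$. In the range that we use, they impose independent conditions, so that the discriminant has normal crossings; we discard the points where this fails. The real oriented blow-up along the discriminant is a manifold with corners $\widehat Y_\Sigma$, with interior $Y_\Sigma$. A point of its boundary is a nodal divisor together with a direction of smoothing at each additional node. Each such node has a vanishing cycle, defined up to sign.

\subsection*{The first step}

Let $\psi\in H^n(S_s^\circ,\QQ)$ for some $s\in Y_\Sigma$, and let $Y^\psi$ be the smallest connected covering of $Y_\Sigma$ on which $\psi$ is single-valued. It extends to a covering of $\widehat Y_\Sigma$. Call an additional node \emph{visible} if $\psi$ is nonzero on its vanishing cycle. Let $\overline Y{}^\psi$ be the part of the extended covering where all additional nodes are visible.

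\begin{theorem}\label{thm:nodes}
Fix $k$, and let $L$ be sufficiently ample. If $\psi$ is not invariant under $\pi_1(Y_\Sigma)$, then
\[
H^q\bigl(\overline Y{}^\psi,\partial\overline Y{}^\psi;\cM\bigr)=0
\]
for all $q\leq k$ and every local system $\cM$.
\end{theorem}

Vanishing for all local systems is equivalent to the same statement in homology. It is therefore enough to treat local systems of the form $\Hom(\cM',\QQ/\ZZ)$, whose cohomology is dual to the homology of $\cM'$. We pass freely between the two points of view.

\subsection*{The second step}

Suppose now that all points of $\Sigma$ have type $A_{2m}$. Since $n$ is odd, their Milnor lattices are unimodular. The orthogonal complement of these lattices in the vanishing lattice of a nearby smooth divisor forms a local system on $Y_\Sigma$. Let $V_\Sigma$ be its fiber, and let $T_\Sigma\to Y_\Sigma$ be the covering given by all isometries with $V_\Sigma$. The group $\Sp(V_\Sigma)$ acts on $T_\Sigma$, and on its extension $\widehat T_\Sigma$ over $\widehat Y_\Sigma$. The space $T$ is a component of $T_\emptyset$.

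We identify $V_\Sigma$ with a lattice of cycles, and write $t_e(u)=u+\langle u,e\rangle e$. An operator $t$ is \emph{quasi-unipotent on} $\xi$ if $(t^i-1)^j\xi=0$ for some $i,j\geq1$. For a unimodular sublattice $Q\subseteq V_\Sigma$, let $\Sp(Q,2)$ be the congruence subgroup of level two, acting trivially on $Q^\perp$.

In the next two propositions, $m\geq k+3$, the bundle $L$ is sufficiently ample, and $\cK$ is any local system on $\Lambda^\circ_\Sigma$.

\begin{proposition}\label{prop:face}
Let $Q\subseteq V_\Sigma$ be unimodular of rank $2m$, and let $e_1,\dots,e_m$ be a basis of a Lagrangian summand of $Q$. Suppose that $\xi\in H_k(T_\Sigma,\cK)$ is fixed by $\Sp(Q,2)$, and comes from the part of $\widehat T_\Sigma$ with exactly $m$ nodes, whose vanishing cycles are $\pm e_1,\dots,\pm e_m$. Then $t_e$ is quasi-unipotent on $\xi$ for every $e\in Q^\perp$.
\end{proposition}

\subsection*{The third step}

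By induction on $k$, there are enough classes of this kind.

\begin{proposition}\label{prop:trans}
For every $e\in V_\Sigma$, the transvection $t_e$ is quasi-unipotent on every element of $H_k(T_\Sigma,\cK)$.
\end{proposition}

\subsection*{Conclusion of the proof}

Assume by induction that $H_q(T_\emptyset,\ZZ)$ is finitely generated for $q<k$. The chains on $T_\emptyset$ are equivalent to a complex of finitely generated free $\ZZ[\Sp(V)]$-modules. The group $\Sp(V)$ is of type $FP_\infty$, and hence so are the homology modules in degrees below $k$. It follows that $H_k(T_\emptyset,\ZZ)$ is finitely generated over $\ZZ[\Sp(V)]$.

Choose a principal congruence subgroup $\Gamma'\subseteq\Sp_{2g}(\ZZ)$ contained in $\Sp(V)$; here $g\geq2$. By Tavgen's theorem \cite{Tavgen}, in the form given in \cite{Gaifullin}, the group $\Sp_{2g}(\ZZ)$ is a finite product of cyclic groups generated by transvections. Reduce the exponents modulo the level and move the remainders to the right. This writes $\Gamma'$ as a finite union of sets $\langle u_1\rangle\cdots\langle u_j\rangle\gamma$, where $u_i,\gamma\in\Gamma'$ and some power of each $u_i$ is a power of some $t_e$.

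By Proposition~\ref{prop:trans}, the $\langle u_i\rangle$-translates of a finitely generated subgroup of $H_k(T_\emptyset,\ZZ)$ span a finitely generated subgroup. The same is then true of the $\Gamma'$-translates. This proves Theorem~\ref{thm:main}. \qed

\section{Topology of the discriminant}\label{sec:tools}

\subsection*{Lefschetz theorems}

Our complexes of sheaves are bounded and weakly constructible: their cohomology sheaves are locally constant along a complex Whitney stratification, but the stalks may be arbitrary. We say that $\cF$ has \emph{depth} $\geq\delta$ if $\mathcal H^q(i_S^!\cF)=0$ for $q<\delta-\dim S$ and every stratum $S$.

We use the following facts; see \cite[Chapter~X]{KS} and \cite[Chapter~6]{Schurmann}. A bound on depth is preserved by direct image from a Zariski-open subset. It drops by at most one on restriction to a hypersurface. On an affine variety, depth $\geq\delta$ implies $H^q_c(\cF)=0$ for $q<\delta$. Finally, suppose that a complex in nonnegative degrees on a manifold $M$ is locally pulled back by a submersion to a manifold of dimension $c$. Then it has depth $\geq\dim M-c$.

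\begin{lemma}\label{lem:lef}
\begin{enumerate}
\item Let $\cF$ have depth $\geq\dim\Lambda-c$ on a projective space $\Lambda$, and let $\Pi$ be any linear subspace of dimension $\ell$. Then $H^q(\Lambda,\cF)\to H^q(\Pi,\cF)$ is bijective for $q<\ell-c$ and injective for $q=\ell-c$.
\item Let $\cF$ have depth $\geq\dim M$ on a manifold $M$, and let $\Pi$ be any submanifold of dimension $\ell$ through $s\in M$. For $q<\ell$, the stalk $\mathcal H^q(\cF)_s$ injects into the $q$-th cohomology of $\cF$ on the link of $s$ in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cut by one hyperplane at a time. In (2), the restriction to $\Pi$ has depth $\geq\ell$, so its cohomology with support in $s$ vanishes below degree $\ell$.
\end{proof}

The point is that $\Pi$ need not be general. We shall choose it to consist of very singular divisors.

\subsection*{Local product structure}

Let $\Lambda_c\subseteq\Lambda$ be the open set of divisors with isolated singularities of total Milnor number at most $c$.

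\begin{lemma}\label{lem:product}
Let $\Lambda\subseteq P$ be defined by linear conditions on the jets of bounded order at each of a bounded number of points. Let $L$ be sufficiently ample.
\begin{enumerate}
\item Near $s\in\Lambda_c$, the space $\Lambda$ is the product of a trivial factor and of spaces $J_y$ of jets of bounded order, one for each singular point $y$ of $S_s$. Up to a change of coordinates, the equation near $y$ depends only on the component in $J_y$. The changes of coordinates can be required to respect given jets or given moving points near $y$, or a smooth curve not contained in $S_s$.
\item For every $\ell$ there is a bounded $c$ such that $\Lambda\setminus\Lambda_c$ has codimension greater than $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply to $s$ the vector fields that respect the given data. The results contain a bounded power of the maximal ideal at $y$. Jet ampleness therefore makes $\Lambda$ a simultaneous versal unfolding of all the germs, which gives (1). For (2), each unassigned singular point imposes one condition, and the codimension of the jets with Milnor number above $c$ tends to infinity with $c$. See \cite{Wall} for versality and for this last fact.
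\end{proof}

The same proof applies to affine spaces of polynomials that separate enough jets.

\begin{lemma}\label{lem:move}
Let $B$ be a complex manifold that parametrizes configurations of a bounded number of points in $X\setminus\Sigma$. Let $\cY\to B$ be the family of the spaces $Y_{\Sigma\cup b}$, with nodes prescribed at $b$. Let $\cM$ be a complex on $\cY$ in nonnegative degrees, with locally constant cohomology. If $L$ is sufficiently ample, then for $q\leq k$ the $q$-th direct image of $\cM$ is a local system on $B$ with fibers $H^q(Y_{\Sigma\cup b},\cM)$.
\end{lemma}

\begin{proof}
Extend $\cM$ by direct image to the bundle of the projective spaces $\Lambda_{\Sigma\cup b}$. Choose a general $(k+1)$-plane $\Pi_b$ in one fiber, and extend it to a family of planes in the nearby fibers. By Lemma~\ref{lem:product}, the family of discriminants is locally trivial over $B$ at every point of $\Pi_b$. Hence the extension commutes with restriction to fibers there, and the nearby planes are still transverse to the strata. Their cohomology is locally constant by Thom's isotopy lemma. By Lemma~\ref{lem:lef}, it computes both the stalks of the direct image and the cohomology of the fibers.
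\end{proof}

Product structures will be used through the following observation.

\begin{lemma}\label{lem:join}
Let $A_\alpha\to B_\alpha$, for $1\leq\alpha\leq\beta$, be maps from nonempty spaces to connected spaces. Let $K$ consist either of all nonempty sets of indices, or of all those that do not contain a fixed nonempty set $I_0$. Then
\[
\operatorname*{hocolim}_{I\in K}\ \prod_{\alpha\in I}A_\alpha\times\prod_{\alpha\notin I}B_\alpha\longrightarrow\prod_\alpha B_\alpha
\]
has $(\beta-3)$-connected homotopy fiber.
\end{lemma}

\begin{proof}
In the first case, the fiber is a join of $\beta$ nonempty spaces. In the second, the join over $I_0$ is replaced by the union of its proper subjoins. That union is $(|I_0|-3)$-connected, because the full join is obtained from it by attaching cells of dimension at least $|I_0|-1$.
\end{proof}

We also use a standard remark about first-quadrant spectral sequences.
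\begin{equation}\label{eq:nil}
\parbox{0.85\textwidth}{If $k+1$ composable morphisms each vanish on the terms of total degree $\leq k$, then their composite vanishes on the abutment in degrees $\leq k$.}
\end{equation}

\subsection*{Branches}

Let $\cG$ be the direct image on $\Lambda$ of the relative cochains of $(\overline Y{}^\psi,\partial\overline Y{}^\psi)$ with coefficients in $\cM$. A \emph{branch} at $s\in\Lambda$ is a component of the preimage of a small ball around $s$. The stalk $\cG_s$ is the product of the relative cochains of all branches at $s$.

The complex $\cG$ has depth $\geq\dim\Lambda$. It is enough to check this on the nodal locus. Along a stratum with $h$ nodes, a branch contributes nothing to the costalk unless all its nodes are visible, and then it contributes only in degrees $\geq h$.

Let $\cZ$ be a constructible set of branches over a locally closed subset of $\Lambda$, closed under specialization within that subset. Keeping only the factors that belong to $\cZ$ defines a quotient $\cG_\cZ$ of the restriction of $\cG$. We write $H^q(\cZ)$ for its cohomology. After triangulating, this is the relative cohomology of a regular neighborhood of $\cZ$ in $\overline Y{}^\psi$. We use the same language for other coverings, and in the presence of parameters.

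A branch at $s$ is \emph{charged} at an isolated singular point $y$ of $S_s$ if $\psi$ is nonzero on the part of the nearby $S^\circ$ inside a Milnor ball around $y$. This is a closed condition on the pair formed by the branch and $y$, and it is constructible by Thom's isotopy lemmas.

If $y\notin\Sigma$, the Milnor lattice at $y$ is generated by vanishing cycles. So the local factor of a charged branch is connected and has nonempty boundary. Taking products, we obtain:
\begin{equation}\label{eq:charged}
\parbox{0.85\textwidth}{A branch that is charged at $k+1$ points outside $\Sigma$ has no relative cohomology in degrees $\leq k$.}
\end{equation}

\subsection*{Ramification}

The next lemma says that the ramification locus of any covering, finite or not, behaves like an ample divisor. Its proof combines the Hartogs--Oka argument for Riemann domains (compare \cite{Takeuchi}) with the Morse theory of Andreotti and Frankel.

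\begin{lemma}\label{lem:ram}
Let $D\subseteq\PP^\ell$ be a hypersurface, and let $Y'$ be a connected covering of its complement, of degree greater than one. Let $O\subseteq Y'$ be a regular neighborhood of the set of branches of degree greater than one. Then $H^q(Y',O;\cM)=0$ for $q<\ell$ and every local system $\cM$.
\end{lemma}

\begin{proof}
Pull the covering back to $\CC^{\ell+1}$. For a point $x$ above $s$, let $\rho(x)$ be the radius of the largest ball around $s$ over which the sheet through $x$ is single-valued. Then $\rho$ is continuous and $\rho\leq|s|$. We claim that $-\log\rho$ is plurisubharmonic.

Let $v$ be a unit vector such that the line $s+\CC v$ meets the cone over $D$ transversely in $\deg D$ points $s+\lambda_iv$. Define $\rho_v(x)$ in the same way as $\rho(x)$, using discs in this line. Near $x$, the function $\rho_v$ is the minimum of $|\lambda_i|$ over a fixed set of indices, so $-\log\rho_v$ is plurisubharmonic. It is bounded above by $-\log\rho$, and therefore extends across the analytic set where transversality fails.

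Coning off a general loop from $s$ shows that the fundamental group of the complement of the discriminant in a ball around $s$ is generated by loops in such discs. Hence $\rho=\inf_v\rho_v$, and the claim follows.

The function $\log|s|-\log\rho$ descends to $Y'$, and its Levi form is bounded below by a positive multiple of the Fubini--Study form $\omega$. Its superlevel sets are cofinal with the regular neighborhoods in the statement, formed with finer and finer triangulations of $\PP^\ell$. By \cite{Richberg}, we may approximate it uniformly by a smooth function $\phi$ with the same properties. Let $t$ be a regular value, and put $B=\{\phi\leq t\}$. It suffices to show that $B$ is obtained from $\partial B$ by attaching cells of dimension at least $\ell$.

Cover $\PP^\ell$ by finitely many small semialgebraic open sets. If they are small enough, every component of their preimages that meets $\{\phi\leq t+1\}$ is a single sheet, and the number of such sheets meeting a given one has a uniform bound. Assign to these sheets natural numbers that tend to infinity and differ by at most one on neighbors. Glue the numbers by a partition of unity pulled back from $\PP^\ell$, and add $-\log$ of the norm of an equation for $D$. The result is a proper function $h$ on $B$, bounded below, whose Levi form is at most a multiple of $\omega$.

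For large $C$, the function $f=h-C\phi$ is proper and bounded below on $B$, and has negative definite Levi form. Perturb it to a Morse function. Its interior critical points have index at least $\ell$. A critical point of $f|_{\partial B}$ affects the pair $(B,\partial B)$ only if $df=\lambda\,d\phi$ with $\lambda>0$, and it then contributes a cell of dimension one more than its index. The Hessian there is the restriction of that of $f-\lambda\phi$, so the index is at least $\ell-1$.
\end{proof}

\section{Detecting a class by nodes: the local case}\label{sec:local}

We first prove a version of Theorem~\ref{thm:nodes} for one family of singularities. Fix $k$ and an ideal $\ida$, equal to $(1)$, $\ida_1$ or $\ida_{2m}$. Put
\[
g_r(w)=w_1^r+\dots+w_n^r,\qquad \sigma=g_r(w)+z^{pr}.
\]
Let $J$ be a small neighborhood of $\sigma$ in the space of polynomials in $\ida$ of some large degree, so that $J$ is versal. We consider zero sets in a Milnor polydisc that is thin in the $z$-direction. We take $\Sigma=\{0\}$ if $\ida\neq(1)$, and $\Sigma=\emptyset$ otherwise. All definitions of the previous sections then make sense with $J$ in place of $\Lambda$.

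\begin{proposition}\label{prop:local}
There are $r_0$ and $p_0$, depending only on $d$, $k$ and $\ida$, with the following property. If $r\geq r_0$ and $p\geq p_0$, then in this local situation $H^q(\overline Y{}^\psi,\partial\overline Y{}^\psi;\cM)=0$ for all $q\leq k$, all $\psi\neq0$ and all $\cM$.
\end{proposition}

The proof uses singular points that can be moved without disturbing the rest of the hypersurface. They play the role of the groups of branch points with trivial total monodromy in the theory of Hurwitz spaces \cite{EVW}.

\subsection*{An affine local system}

Consider the projection of one of our hypersurfaces to the $z$-line, with fibers $F_z$, and represent $\psi$ by a cocycle. For a regular value $z$, let $\cT_z$ be the set of cochains $\eta$ on $F_z$ with $d\eta=\psi$, modulo coboundaries (modulo constants if $n=1$). It is a torsor under $\widetilde H^{n-1}(F_z,\QQ)$, and these torsors form a local system $\cT$. A primitive of $\psi$ over an open set gives a flat section of $\cT$.

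For the converse we need a condition on the singular fibers. If $n=1$, call a fiber \emph{mild} when it has a reduced point. If $n\geq3$, call it mild when the sum of the Milnor lattices of its singular points injects into $H^{n-1}(F,\QQ)$ by duality, where $F$ is a nearby smooth fiber. A fiber with a single node is mild, because $r>2$ and $n-1$ is even.

\begin{lemma}\label{lem:flat}
\begin{enumerate}
\item Let $\Omega$ be the complement of finitely many disjoint discs in the base, and let $\psi$ be a class on the smooth locus of the hypersurface over $\Omega$. If $n=1$, assume that $\psi$ vanishes on the full preimage of the boundary of each disc. Suppose that all singular fibers over $\Omega$ are mild, and that $\cT$ has a flat section over the regular values in $\Omega$. Then $\psi=0$.
\item If $r$ is large in terms of $c$, every fiber $g_r(w)+(\text{terms of lower degree})=0$ of total Milnor number at most $c$ is mild.
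\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $n\geq3$. By the Leray spectral sequence, $\psi$ vanishes over the regular values. By the Gysin sequence, it comes from the groups $H^{n-2}(F_z^{\mathit{reg}},\QQ)$ of the singular fibers. Since $H^{n-2}(F,\QQ)=0$, these groups are the kernels of the maps in the definition of mildness.

If $n=1$, then over the regular values $\psi$ is pulled back from the base. The class on the base has no residue around the discs by assumption. It has none at a critical value, because $\psi$ extends over a reduced point of the fiber. So it is zero.

(2) This is clear for $n=1$, so let $n\geq3$. Mildness is unchanged in an equisingular family. We may thus scale a determining jet at each singular point by a small constant, and alter the higher terms, as long as no other singular point appears. For large $r$, we reach in this way a small deformation of a polynomial that has, at each of the points, a singularity $\sum w_i^{b_i}$ with large pairwise coprime exponents. The Milnor lattices of these singularities are unimodular \cite{Brieskorn} and contain the given ones.
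\end{proof}

\subsection*{A complex of arcs}

Let $C$ be a connected oriented surface of finite type, and let $\cT$ be a local system of sets on $C$ that has no global section. Suppose given $\nu_0$ marked points, each with a \emph{label} in the fiber of $\cT$. An embedded arc between two marked points, avoiding the others, is \emph{good} if transport along it does not match the two labels. Let $\cX$ be the complex of isotopy classes of systems of good arcs that are disjoint, even at their endpoints.

\begin{lemma}\label{lem:arcs}
If $\nu_0\geq3j+5$, then $\cX$ is $j$-connected.
\end{lemma}

\begin{proof}
We adapt the argument of \cite[Theorem~3.8]{BFMWZ}, which treats all arcs. Every homotopy class of paths in $C$ between two marked points contains an embedded arc. Since $\cT$ has no section, there is a good arc $\gamma$, say from $x_1$ to $x_2$. This settles $j=-1$, and we proceed by induction. Note that deleting embedded trees from $C$ preserves the hypotheses.

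Let $\cX_0\subseteq\cX$ be spanned by the arcs that end at neither $x_1$ nor $x_2$. Add to it first the arcs that end at $x_2$ but not at $x_1$, and then those that end at $x_1$. Each vertex is attached along a complex of the same kind with at least $\nu_0-3$ marked points. Hence $(\cX,\cX_0)$ is $j$-connected. It remains to contract, inside $\cX$, a finite subcomplex $K\subseteq\cX_0$ of dimension at most $j$.

Represent the vertices of $K$ by arcs in general position with $\gamma$, so that adjacent vertices give disjoint arcs. Let $\delta$ be the arc that crosses $\gamma$ nearest to $x_1$. Push it along $\gamma$ over $x_1$ to get an arc $\delta'$. This arc is good, because $\cT$ is defined at $x_1$.

The neighbors of $\delta$ in $K$ avoid the tree formed by $\delta$ and the segment of $\gamma$ up to $x_1$. The complex $\cX'$ for the complement of this tree is $(j-1)$-connected, so the join $\{\delta,\delta'\}*\cX'$ is $j$-connected. Replacing $\delta$ by $\delta'$ therefore changes the map $K\to\cX$ by a homotopy, and it removes one crossing. After finitely many steps, $K$ maps into the star of $\gamma$.
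\end{proof}

\subsection*{Clusters}

A \emph{cluster} at $a\neq0$ is an ordinary $r$-fold point at $(a,0)$. The fiber over $a$ is then equisingular with the cone $g_r=0$. After smoothing, the part of the hypersurface over a small disc $D_a$ is a Milnor fiber of the cluster, and so has $\widetilde H^{n-1}=0$. If the cluster is not charged, then $\psi$ has an essentially unique primitive there. This primitive gives a flat section of $\cT$ along $\partial D_a$, which we call the \emph{label} of the cluster.

Fix an integer $\nu<p$, and introduce parameters $a=(a_1,\dots,a_\nu)$. We work in a small ball around $(\sigma,0)$ in $J\times\CC^\nu$. For $I\subseteq\{1,\dots,\nu\}$, let $W_I$ be the manifold of pairs $(s,a)$ such that the $a_j$ with $j\in I$ are distinct and nonzero, and $s-\varepsilon_j$ has a cluster at $a_j$, where $\varepsilon_j=s(a_j,0)$.

Pull the pair $(\overline Y{}^\psi,\partial\overline Y{}^\psi)$ back to $W_I$. Consider its branches over the locus where $\varepsilon_j=0$ for all $j\in I$. Let $\cZ_I$ be the set of those branches for which
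\begin{enumerate}
\item[(a)] none of the clusters at $a_j$, $j\in I$, is charged, and
\item[(b)] $\psi$ is nonzero over the complement of the discs $D_{a_j}$, $j\in I$.
\end{enumerate}
Both conditions are locally constant. There are compatible restriction maps $H^q(\cZ_{I'})\to H^q(\cZ_I)$ for $I'\subseteq I$, and $H^q(\cZ_\emptyset)$ is the group in Proposition~\ref{prop:local}.

\begin{lemma}\label{lem:null}
Let $\nu_0=5k+5$, and let $r$ be large in terms of $d$, $k$, $\nu$ and $\ida$. If $|I\setminus I'|\geq\nu_0$, then $H^q(\cZ_{I'})\to H^q(\cZ_I)$ is zero for $q\leq k$.
\end{lemma}

\begin{proof}
We may assume that $|I\setminus I'|=\nu_0$. Put
\[
f(z)=\prod_{j\in I}(z-a_j),\qquad s'(z,w)=f(z)^{-r}s\bigl(z,f(z)w\bigr).
\]
The pairs $(s,a)$ for which $s'$ is a polynomial in $\ida$ form a vector bundle $E$ over $\CC^\nu$. Suppose that the $a_j$ with $j\in I$ are distinct and nonzero. Then $s$ has clusters at these points exactly when $(s,a)\in E$ and the fibers of $s'$ over them are smooth. The other singular points of $s$ correspond to those of $s'$, and have the same types. Only a bounded range of $w$ matters for $s'$, because $\partial s/\partial w\neq0$ where $|w|\gg|f(z)|$.

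By the local product structure, $H^q(\cZ_I)$ is the cohomology of a pair $(M,\partial M)$. Here $M$ is a covering of the torus bundle, with coordinates $\arg\varepsilon_j$, over the open part of $E$ that has no unassigned singularities, and the faces with visible nodes are attached to it.

\emph{Step 1: removing the terms of high degree.}
Let $p'=p-|I|$, and give $z$ and $w$ the weights $1$ and $p'$. Let $\cA$ be the affine space of polynomials in $\ida$ of the form
\[
g_r(w)+z^{p'r}+(\text{terms of lower weight}).
\]
The condition $s'\in\cA$ defines a submanifold $E_0\simeq\cA\times\CC^\nu$ of $E$. Let $M_0$ be the part of $M$ above it.

The space $\cA$ is stable under adding polynomials in $\ida$ of degree below $r$. By Lemma~\ref{lem:product}(2), there is a closed algebraic subset of $\cA$, of codimension greater than $2k+2$, outside which the total Milnor numbers of $s'$ and of each of its fibers are bounded independently of $r$. A general linear germ $\Pi\subseteq E_0$ of dimension $k+1$ through $(\sigma,0)$ avoids this subset away from $(\sigma,0)$.

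At the other points of $\Pi$, the ideal $(s',\partial s'/\partial w,f\,\partial s'/\partial z)$ has colength bounded independently of $r$. For large $r$, the family $E_0$ is therefore already versal for $s'$ together with the divisor $f=0$ and the condition at the origin. So near these points, $M$ is a product of $M_0$ with a trivial factor. Now apply Lemma~\ref{lem:lef}(2) to the direct image on $E$ of the cochains of $(M,\partial M)$. The restriction to the link in $\Pi$ factors through $M_0$, and we conclude that
\[
H^q(M,\partial M)\to H^q(M_0,\partial M_0)
\]
is injective for $q\leq k$.

By weighted scaling, we may replace the small ball in $E_0$ by all of $\cA\times\CC^\nu$. We may also delete the subset of high codimension above, since this does not affect degrees $\leq k$. By Lemma~\ref{lem:flat}(2), all singular fibers of $s'$ are then mild.

\emph{Step 2: moving the clusters.}
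Fix $s'$, including the smoothing directions at its nodes, and all $a_j$ with $j\notin I\setminus I'$. The remaining $\nu_0$ clusters move freely in the configuration space of
\[
C=\CC\setminus\bigl(\{0\}\cup\{a_j: j\in I'\}\cup\{\text{critical values of $z$ on $s'=0$}\}\bigr).
\]
Choose a point of $M_0$ in this fiber. The substitution $w\mapsto f(z)w$ identifies the hypersurfaces of $s$ and $s'$ away from the discs. So $\cT$ has trivial linear monodromy around each moving cluster, and the label extends it across the disc. We obtain a local system $\cT$ on $C$, with $\nu_0$ labelled points.

It has no global section, by condition (b) and Lemma~\ref{lem:flat}(1). For $n=1$, the extra hypothesis of that lemma holds because the preimage of each $\partial D_{a_j}$ bounds a Milnor fiber. The conclusion also holds over $\partial M_0$, since $\psi$ is nonzero on the link of a visible node.

Add to the configuration space the faces on which disjoint pairs of points collide, by real oriented blow-up. The universal covering of the result is contractible. Its faces are contractible as well, and correspond to systems of disjoint arcs. Hence the locus with at least $k+1$ collisions along good arcs has the homotopy type of the poset of simplices of $\cX$ with at least $k+1$ vertices. By Lemma~\ref{lem:arcs}, $\cX$ and the links of its simplices with at most $k$ vertices are $k$-connected. So this poset is $k$-connected.

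Add these faces in all fibers, which does not change the homotopy type of $(M_0,\partial M_0)$. Let $M_1$ be the locus with at least $k+1$ good collisions. The projection that forgets the moving clusters is locally a product on its source. Duality and base change for cohomology with compact support thus give
\[
H_q(M_0,M_1)=H_q(\partial M_0,\partial M_0\cap M_1)=0\qquad(q\leq k),
\]
with arbitrary local coefficients; here $\partial M_0$ still denotes the nodal boundary. Consequently, every class in $H_q(M_0,\partial M_0)$ is represented by a compact relative cycle in $M_1$.

\emph{Step 3: the collisions are charged.}
At a collision, $f$ acquires a double root $a$ that is a regular value for $s'$. Then $s$ has a semi-quasihomogeneous singularity at $(a,0)$. Its Milnor fiber is the part of the hypersurface over a disc that contains both clusters. A primitive of $\psi$ on this Milnor fiber would match the two labels along the short arc between them. Hence a good collision is charged.

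A compact subset of $M_1$ therefore maps to a compact set of branches in $\cZ_{I'}$, each charged at $k+1$ unassigned singular points. By \eqref{eq:charged}, any class in $H^q(\cZ_{I'})$ vanishes on a neighborhood of this set. Push the cycle from Step~2 slightly off the collision faces, and then take the $|\varepsilon_j|$ small enough. The cycle now lies in that neighborhood, so the class vanishes on it. By Step~1, the class restricts to zero in $H^q(\cZ_I)$.
\end{proof}

\subsection*{Conclusion of the argument}

Let $\beta=4k+3$. Divide the indices into $\beta$ blocks $B_\alpha$ of size $(k+1)\nu_0$, and $2k+1$ spare indices. This fixes $\nu$, and we put $p_0=\nu+1$. Choose chains
\[
B_\alpha=B_\alpha^0\supset B_\alpha^1\supset\dots\supset B_\alpha^{k+1}=\emptyset
\]
that lose $\nu_0$ elements at each step. For a nonempty set $A$ of blocks, put $I^l_A=\bigcup_{\alpha\in A}B^l_\alpha$.

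Let $C^l$ be the total complex of the \v Cech diagram formed by the cochains of the $\cZ_{I^l_A}$. Then $C^{k+1}$ computes $H^*(\cZ_\emptyset)$. By Lemma~\ref{lem:null} and \eqref{eq:nil}, the map $H^q(\cZ_\emptyset)\to H^q(C^0)$ is zero for $q\leq k$. We finish the proof by showing that it is injective.

Let $\Pi$ be the manifold of pairs
\[
\Bigl(g_r(w)+z^{(p-\nu)r}\prod_{j=1}^\nu(z-a_j)^r,\ a\Bigr),
\]
where $a$ lies in a general linear subspace of dimension $k+1$. Call $a_j$ \emph{simple} if it is nonzero and differs from all the other $a_i$; there is then a cluster at $a_j$. For $a\neq0$, all but at most $2k$ of the $a_j$ are simple. We can therefore choose closed subsets $\Pi_\alpha$ of the link of $(\sigma,0)$ in $\Pi$, such that all $a_j$ with $j\in B_\alpha$ are simple on $\Pi_\alpha$, and every point lies in at least $\beta-2k$ of these subsets.

Restrict the term of $C^0$ indexed by $A$ to $\bigcap_{\alpha\in A}\Pi_\alpha$. This gives a complex of sheaves $\cG'$ on the link, and a morphism $\cG\to\cG'$. By Lemma~\ref{lem:lef}(2), it is enough to prove that the cone of this morphism has no cohomology sheaves in degrees below $k$. We check this for one branch at one point of the link.

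Consider the blocks $\alpha$ for which the point lies in $\Pi_\alpha$. If more than $k$ of them contain a charged cluster, then the contributions of the branch to both stalks vanish in degrees $\leq k$, by \eqref{eq:charged}. Otherwise, at least $k+3$ of the blocks contain no charged cluster. Let $K$ be the collection of nonempty sets of such blocks whose union satisfies (b).

We claim that $K$ has one of the two forms in Lemma~\ref{lem:join}. Suppose that (b) fails for two unions of blocks $I_1$ and $I_2$. Take a general hypersurface in the branch; each of its singular fibers has a single node. The two primitives of $\psi$ give flat sections of $\cT$. These agree near a spare simple cluster, by the uniqueness of primitives there. They therefore glue to a section outside the discs of $I_1\cap I_2$, and (b) fails for $I_1\cap I_2$ by Lemma~\ref{lem:flat}(1). Since (b) holds for the empty set, the claim follows.

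Now use the local product structure, with changes of coordinates that preserve the axis $w=0$. An uncharged cluster contributes a connected factor with no visible nodes, and $W_{\{j\}}$ cuts out a nonempty subspace of this factor. The stalk of $\cG'$ is the cohomology of the pullback to our branch of the homotopy colimit in Lemma~\ref{lem:join}. Its homotopy fiber is $k$-connected. This proves Proposition~\ref{prop:local}. \qed

\section{Detecting a class by nodes: the global case}

We now prove Theorem~\ref{thm:nodes}. Let $R_c$ be the set of branches over $\Lambda_c$ that are charged at some point.

\begin{lemma}\label{lem:inj}
For a bounded $c$, the map $H^q(\Lambda,\cG)\to H^q(R_c)$ is injective for $q\leq k$.
\end{lemma}

\begin{proof}
Choose $c$ so that a general $(k+1)$-plane $\Pi$ lies in $\Lambda_c$. Restriction to $\Pi$ is injective by Lemma~\ref{lem:lef}. Over $\Pi$, the covering $Y^\psi$ is connected by Zariski's theorem, and it has degree greater than one because $\psi$ is not invariant. Let $R'$ be its set of branches of degree greater than one.

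A node in the family can be specialized to a cusp, so its vanishing cycle meets some cycle in $S^\circ$ nontrivially. By the Picard--Lefschetz formula, every branch that contains a visible node belongs to $R'$. Away from $R'$, the complex $\cG$ thus agrees with the direct image of $\cM$. Lemma~\ref{lem:ram} then shows that $H^q(\Pi,\cG)\to H^q(R')$ is injective for $q\leq k$.

It remains to see that $R'\subseteq R_c$. On an uncharged branch, $\psi$ lifts to the cohomology of $S^\circ$ relative to its parts in the Milnor balls. The local monodromy acts trivially on that group, so the branch has degree one.
\end{proof}

\begin{lemma}\label{lem:zero}
For every $c$ there is a bounded $c'\geq c$ such that $H^q(R_{c'})\to H^q(R_c)$ is zero for $q\leq k$, provided that $L$ is sufficiently ample.
\end{lemma}

\begin{proof}
On $\Lambda_c\times X^{l+1}$, consider the quotient of the pullback of $\cG$ given by the branches that are charged at all of $y_0,\dots,y_l$. Let $\cG_{c,l}$ be its direct image on $\Lambda\times X^{l+1}$. A branch in $R_c$ is charged at a nonempty finite set of points, and the \v Cech nerve of such a set is contractible. This yields a spectral sequence
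\[
E_1^{l,q}=H^q(\Lambda\times X^{l+1},\cG_{c,l})\Longrightarrow H^{l+q}(R_c).
\]
Apply \eqref{eq:nil} to this spectral sequence, and to the Leray spectral sequences of the projections to $X^{l+1}$. It then suffices to find, for each $c$, a bounded $c'$ such that
\begin{equation}\label{eq:fiber}
H^q(\Lambda\times\{y\},\cG_{c',l})\to H^q(\Lambda\times\{y\},\cG_{c,l})
\end{equation}
vanishes for all $q,l\leq k$ and all $y\in X^{l+1}$.

By Lemma~\ref{lem:product}, over $\Lambda_c$ the complex $\cG_{c,l}$ is locally pulled back from a manifold of bounded dimension $c_1$. Its restriction to $\Lambda\times\{y\}$ therefore has depth $\geq\dim\Lambda-c_1$. Put $\ell=k+c_1$. By Lemma~\ref{lem:lef}, the target of \eqref{eq:fiber} injects into the cohomology of any $\ell$-plane $\Pi$. We need only find $\Pi\subseteq\Lambda_{c'}$ along which $\cG_{c',l}$ has no cohomology sheaves in degrees $\leq k$.

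Choose $\ell+1$ distinct integers $r_i$ that are large enough for Proposition~\ref{prop:local}. Choose also $\ell+1$ distinct large multiples $b_j$ of their product. At each point among $y_0,\dots,y_l$, require that a high jet of the section be a linear combination of the $g_{r_i}(w)$ and the $z^{b_j}$. At points of $\Sigma$ we use the given coordinates. Let $\Pi$ be a general $\ell$-plane in the resulting linear system. By Lemma~\ref{lem:product}(2), it lies in $\Lambda_{c'}$ for a bounded $c'$ that does not depend on $y$.

For each member of $\Pi$, some $g_{r_i}$ and some $z^{b_j}$ occur at $y_0$ with nonzero coefficients. Multiply each coordinate by a suitable unit, and then use finite determinacy. This brings the germ at $y_0$ into the form $g_r(w)+z^{pr}$, with $r\geq r_0$ and $p\geq p_0$, and it preserves any prescribed ideal.

A branch at this member is a covering of a product of local pairs. If it is charged at $y_0$, then the factor at $y_0$ is the pair of Proposition~\ref{prop:local}. Hence the branch has no relative cohomology in degrees $\leq k$.
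\end{proof}

The injective map of Lemma~\ref{lem:inj} factors through the zero map of Lemma~\ref{lem:zero}. This proves Theorem~\ref{thm:nodes}. \qed

\section{Collisions of nodes}

In this section we prove Proposition~\ref{prop:face}. Let $E$ be the span of $e_1,\dots,e_m$, and put $V'=Q^\perp\simeq E^\perp/E$. For orthogonal vectors $u$ and $v$, define
\[
x(u,v)=t_{u+v}^2t_u^{-2}t_v^{-2}\colon\ y\mapsto y+2\langle y,u\rangle v+2\langle y,v\rangle u .
\]
Let $U$ be the group generated by the $x(e_j,v)$ with $v\in E^\perp$. The elements with $v\in E$ generate a central subgroup, which lies in $\Sp(Q,2)$. The quotient of $U$ by this subgroup is the abelian group $A=E\otimes V'$. Hence $\ZZ[U]\xi\simeq\ZZ[A]/\idb$ for an ideal $\idb$, and $\idb$ is stable under the stabilizer of $E$ in $\Sp(Q,2)$.

\begin{lemma}\label{lem:eichler}
For every $e\in V'$, the element $x(e_1,e)$ is quasi-unipotent on $\xi$.
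\end{lemma}

We assume the contrary. We shall construct a $U$-module that detects $\xi$, and then show that this module detects no homology of the face from which $\xi$ comes.

\subsection*{Choice of coefficients}

By our assumption, there is a homomorphism $\chi$ from $\ZZ[A]/\idb$ to a field such that $\chi(e_1\otimes e)$ has infinite order. Choose a nonzero homomorphism $\psi\colon V'\to\QQ$ that vanishes on all $v$ for which $\chi(e_1\otimes v)$ has finite order. Consider the elements
\begin{equation}\label{eq:elements}
x(e_j,v)-1,\qquad j\geq2,\quad v\in E^\perp,\quad \psi(v)\neq0 .
\end{equation}
The substitution $e_j\mapsto e_j+2ie_1$, for $j\geq2$, is induced by an element of $\Sp(Q,2)$. Composing $\chi$ with it gives another character that kills $\idb$. For large $i$, this character is nonzero on any given product of elements \eqref{eq:elements}. So no such product lies in $\idb$, and there is a prime ideal $\idq\supseteq\idb$ that contains none of the elements \eqref{eq:elements}.

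Let $\cI$ be the injective hull of $\ZZ[A]/\idq$ as a $\ZZ[U]$-module. \emph{Each element $x-1$ in \eqref{eq:elements} acts bijectively on $\cI$.} It is surjective because it is not a zero divisor in $\ZZ[U]$. To see that it is injective, note that the conjugates of $x$ in $U$ commute with each other. If $x$ fixed a nonzero vector, then every element of the submodule generated by this vector would be killed by a product of conjugates of $x-1$. That submodule meets the domain $\ZZ[A]/\idq$, where such a product acts injectively.

Call a $U$-module \emph{negligible} if it has no nonzero homomorphism to $\cI$. This property passes to subquotients, extensions and direct sums. The module $\ZZ[U]\xi$ is not negligible.

Let $F_h$ be the space of points of $\widehat T_\Sigma$ with exactly $m+h$ ordered nodes, where the first $m$ vanishing cycles are $\pm e_1,\dots,\pm e_m$, and $\psi$ is nonzero on the remaining ones $\delta_1,\dots,\delta_h$. The group $U$ acts freely on $F_h$. For a configuration $b$ of $m+h$ points, let $F_h(b)$ be the part of $F_h$ with nodes at $b$. It is a covering of a torus bundle over $Y_{\Sigma\cup b}$.

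Since $\cI$ is injective, we have
\[
\Hom_U\bigl(H_q(F_h(b),\cK),\cI\bigr)=H^q\bigl(F_h(b)/U,\Hom(\cK,\cI)\bigr)=H^q(Y_{\Sigma\cup b},\cM),
\]
where $\cM$ is the direct image of $\Hom(\cK,\cI)$. By Lemma~\ref{lem:move}, for $q\leq k$ these groups form a local system on the space of configurations, and they compute the direct images for the total family.

We shall prove that they vanish for $q\leq k$ and $h\leq 2k+3$. The case $h=0$ shows that $H_k(F_0,\cK)$ is negligible. As $\ZZ[U]\xi$ is a subquotient of this module, that is the desired contradiction.

\subsection*{Many visible nodes}

Suppose that $h\geq k+2$. For $1\leq j\leq k+2$, place the node of $e_{j+1}$ at the origin of a coordinate chart, and the node of $\delta_j$ at $(\tau_j,0)$ in the same chart, where $\tau_j$ lies in a small punctured disc $\Delta^*$. Take the charts to be disjoint, and keep the other nodes fixed.

Since $d\geq2$, the loops in $(\Delta^*)^{k+2}$ are contractible in the space of configurations. Our local systems are therefore constant on $(\Delta^*)^{k+2}$. By considering the lowest nonzero one, we see that it is enough to show that the total family over $(\Delta^*)^{k+2}$ has no cohomology in degrees $\leq k$.

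The ideals $(z(z-\tau_j),w)^2$ have constant colength, so the linear systems extend to a projective bundle over the whole polydisc. Extend $\cM$ to this bundle by direct image. The cohomology in question is that of the central fiber, on which the extension has depth at least the dimension. By Lemma~\ref{lem:lef}, it injects into the cohomology of a general $(k+1)$-plane $\Pi$ in the central fiber.

A general element of $(z^2,w)^2$ has an $A_3$-singularity. So each member of $\Pi$ has an $A_3$-singularity in at least one of the $k+2$ charts, say the $j$-th. Near this member, the family is the product of the punctured $\tau_j$-disc with another factor.

Going around the disc performs a full twist on the four roots of the $A_3$-singularity, up to twists at the two nodes. By the chain relation, the full twist acts as $t^2_{e_{j+1}+\delta_j}$, for a suitable sign of $\delta_j$. The local fundamental group of the torus bundle thus has a central element with monodromy $x(e_{j+1},\delta_j)\in U$. This element acts trivially on $\cK$, so it acts on $\Hom(\cK,\cI)$ by an operator $x$ with $x-1$ bijective. A central element acts trivially on cohomology. Hence all stalks along $\Pi$ vanish, as required.

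\subsection*{Few visible nodes}

For $h\leq k+1$ we use descending induction. Let $s\in Y_{\Sigma\cup b}$ be the image of a point of $F_h(b)$, and let $S^\circ$ be the smooth locus of $S_s$. Map $H_n(S^\circ,\QQ)$ to the homology of a nearby smooth divisor, and project orthogonally to $V_\Sigma\otimes\QQ$. The image is the orthogonal complement of the vanishing cycles of the nodes. In this way $\psi$ defines a nonzero class in $H^n(S^\circ,\QQ)$, which we again call $\psi$.

This class is not invariant under $\pi_1(Y_{\Sigma\cup b})$. If $h>0$, a loop around the divisor where the node of $\delta_1$ degenerates changes the sign of $\delta_1$.

If $h=0$, then $\psi$ vanishes on all the Milnor lattices. It therefore comes from $S_s$, and so from a resolution of $S_s$. Suppose that it were invariant. By Deligne's semisimplicity and global invariant cycle theorems \cite[4.2.6 and 4.1.1]{Deligne}, it would come from a resolution of the incidence variety in $\Lambda_{\Sigma\cup b}\times X$. Over $X\setminus(\Sigma\cup b)$ that variety is a projective bundle. So $\psi$ would come from $H^n(X\setminus(\Sigma\cup b),\QQ)=H^n(X,\QQ)$. This is impossible, because $\psi$ is nonzero on a vanishing class.

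Thus $F_h(b)$ is a fibration over a union of coverings $Y^\psi$ to which Theorem~\ref{thm:nodes} applies. After attaching the faces with visible nodes, we find that for $q\leq k$ its homology is a quotient of the homology of the boundary.

Cover the boundary by its closed faces. For $1\leq i\leq k+1$, the disjoint union of the ordered $i$-fold intersections is homotopy equivalent to the part of $F_{h+i}$ whose first $m+h$ nodes are at $b$. By induction and Lemma~\ref{lem:move}, its homology is negligible in degrees $\leq k$. The Mayer--Vietoris spectral sequence shows that the same is true of $F_h(b)$. This completes the proof of Lemma~\ref{lem:eichler}. \qed

\subsection*{Conclusion of the argument}

Let $e\in V'$. By Lemma~\ref{lem:eichler}, some power $x=x(e_1,e)^i$ satisfies $(x-1)^j\xi=0$. Choose $\gamma\in\Sp(Q,2)$ with $\langle e_1,\gamma e_1\rangle\neq0$, and put $y=\gamma x\gamma^{-1}=x(\gamma e_1,e)^i$. Since $\gamma$ fixes $\xi$, we also have $(y-1)^j\xi=0$.

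A direct calculation gives $yxy^{-1}=tx$, where $t$ is $t_e$ raised to the nonzero power $\pm8i^2\langle e_1,\gamma e_1\rangle$. The element $t$ commutes with $x$ and $y$. Hence $y^l\xi$ is killed by $(t^lx-1)^j$.

But $\xi$ is an integral linear combination of $y\xi,\dots,y^j\xi$. So $\xi$ is killed both by $\prod_{l=1}^j(t^lx-1)^j$ and by $(x-1)^j$. The ideal generated by these two elements contains a power of $\prod_{l=1}^j(t^l-1)$. Thus $t_e$ is quasi-unipotent on $\xi$, and Proposition~\ref{prop:face} is proved. \qed

\section{Completing the proof of the main theorem}

It remains to prove Proposition~\ref{prop:trans}. We fix $m$ and use induction on $k\leq m-3$, for all $\Sigma$ and $\cK$ at once; there is nothing to prove for $k<0$. Fix $e\in V_\Sigma$. Let $\cC$ be the class of $\ZZ[t_e^{\pm1}]$-modules on all of whose elements $t_e$ is quasi-unipotent. It is closed under subquotients, extensions and direct sums.

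We need A'Campo's theorem \cite{ACampo}. The monodromy group of an $A_{2m}$-singularity with Milnor lattice $Q$ contains $\Sp(Q,2)$, and it acts on $Q/2Q$ through the permutations of the $2m+1$ roots.

\subsection*{Singularities orthogonal to a given class}

\begin{lemma}\label{lem:orth}
Let $Q\subseteq Q'$ be the Milnor lattices for the adjacency of $A_{2m}$ to $A_{4m}$. Every homomorphism $\phi\colon Q'\to\ZZ$ has a translate under the monodromy group of $A_{4m}$ that vanishes on $Q$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is primitive. Modulo $2$, it is given by a coloring of the $4m+1$ roots in two colors. Some $2m+1$ roots have the same color, so after a permutation $\phi$ is even on $Q$. It is then congruent modulo $2$ to a primitive homomorphism that vanishes on $Q$. The group $\Sp(Q',2)$ is transitive on the primitive vectors in a residue class.
\end{proof}

Choose points $x_1,\dots,x_{k+3}$ outside $\Sigma$, with local coordinates. Let $\Pi$ be a general $(k+1)$-plane among the members of $\Lambda_\Sigma$ that lie in $\ida_{4m}$ at all these points. Choose a bounded $c$ such that $\Lambda_c$ contains $\Pi$ and the spaces $Y_{\Sigma\cup I}$ that appear below.

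For a nonempty subset $I$ of the chosen points, consider the members of $\Lambda_c$ that lie in $\ida_{2m}$ and have type exactly $A_{2m}$ at each point of $I$. Let $\cZ_I$ be the set of branches of $T_\Sigma$ over this locus for which the Milnor lattices at $I$ are orthogonal to $e$. Its regular neighborhood is stable under $t_e$. We write $H_q(\cZ_I)$ for the homology of that neighborhood, with coefficients in $\cK$.

The homotopy colimit of these neighborhoods maps onto $H_k(T_\Sigma,\cK)$. Indeed, by Lemma~\ref{lem:lef} it is enough to compare the two sides over each branch along $\Pi$. Such a branch covers a product of local factors. At each $x_i$, take the connected covering of the local factor on which the pairing of $e$ with the Milnor lattice is single-valued. The singularity at $x_i$ deforms to $A_{4m}$. So by Lemma~\ref{lem:orth}, this covering meets the neighborhood of an $A_{2m}$-stratum orthogonal to $e$. Lemma~\ref{lem:join} now shows that the homotopy fiber over the branch is $k$-connected.

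\subsection*{The induction}

By Lemma~\ref{lem:product}, the neighborhood of $\cZ_I$ is homotopy equivalent to a disjoint union of fiber bundles over $T_{\Sigma\cup I}$, one for each choice of the Milnor lattices $Q_i\subseteq e^\perp$. The fiber is the product of the marked local discriminant complements of the $A_{2m}$-singularities at $I$. The transvection $t_e$ acts only on the base.

These singularities are simple, so the homology groups of the fibers extend to local systems on $\Lambda^\circ_{\Sigma\cup I}$. By induction, $H_q(\cZ_I)$ lies in $\cC$ for $q<k$. It follows that, modulo $\cC$, the group $H_k(T_\Sigma,\cK)$ is generated by the images of the $H_k(\cZ_I)$ with $|I|=1$.

Fix such an $I$ and a lattice $Q\subseteq e^\perp$, and let $Z$ be the corresponding bundle. We draw two more conclusions from the induction.

First, $\Sp(Q,2)$ acts on $Z$ fiberwise, and by A'Campo's theorem it preserves each component of a fiber. It therefore acts trivially on the bottom row of the Serre spectral sequence. The other terms of total degree $k$ lie in $\cC$. Thus $(\gamma-1)H_k(Z,\cK)$ lies in $\cC$ for each $\gamma\in\Sp(Q,2)$.

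Second, an $A_{2m}$-singularity deforms to $m$ nodes, whose vanishing cycles form a basis of a Lagrangian summand of $Q$. Attach the nodal faces to the fibers of $Z$, and let $Z'$ be the subbundle with $m$ nodes. It meets every component of every fiber. Hence $H_k(Z,Z';\cK)$ lies in $\cC$.

By the second conclusion, we need only consider a class $\zeta\in H_k(Z,\cK)$ that comes from the part of $Z'$ with given vanishing cycles $\pm e_1,\dots,\pm e_m$. The group $\Sp(Q,2)$ is finitely generated and commutes with $t_e$. So by the first conclusion, $(t_e^i-1)^j\zeta$ is fixed by $\Sp(Q,2)$ for some $i,j\geq1$. This class still comes from the same part of $Z'$, and so its image in $H_k(T_\Sigma,\cK)$ satisfies the hypotheses of Proposition~\ref{prop:face}.

Therefore $t_e$ is quasi-unipotent on the image of $\zeta$. This proves Proposition~\ref{prop:trans}, and with it Theorem~\ref{thm:main}. \qed

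\section{Additional thoughts and questions}

\subsection*{Odd dimension}

We used that $d$ is even in an essential way in the last two sections. There, the vanishing cycle of a node is isotropic, and the collision of two nodes produces a unipotent monodromy operator. For odd $d$, isotropic vanishing classes first occur at singularities that are not simple.

\begin{question}
Does Theorem~\ref{thm:main} hold for odd $d\geq3$?
\end{question}

\subsection*{Explicit answers}

Our proof shows that the groups $H^q(T,\QQ)$ are finite-dimensional, but it does not compute them. To deduce them from the stable cohomology of $\Psm$ with twisted coefficients, one would need two more facts. The first is that the whole of $\Gamma$ acts algebraically. The second is that the highest weights that occur are bounded independently of $L$. The simplest case asks whether the tube mapping sees everything.

\begin{question}
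Let $d$ be even, let $L$ be sufficiently ample, and let $\alpha\neq0$. Is Schnell's map $H^d(X,\QQ)\prim\to H^1(T\van(\alpha),\QQ)$ an isomorphism?
\end{question}

\end{document}
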